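\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Divh}{\Div_h}

\title[Well-posedness by noise for conservation laws]
{Well-posedness by transport noise for systems of conservation laws on Riemannian manifolds}
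\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study systems of conservation laws with transport noise,
$$
d\rho+\Divh f(t,x,\rho)\,dt+\eps\sum_{i=1}^N\Divh(\rho\,a_i)\circ dW^i=0,
$$
on a closed Riemannian manifold of dimension $d\ge2$. For each $\alpha<1/2$ we construct finitely many divergence-free $C^\alpha$ vector fields $a_i$ such that, for every $\eps>0$ and every flux that is Lipschitz in $\rho$, the initial-value problem has exactly one weak $L^2$ solution. The solution is global, the data may be large, and no entropy condition is imposed. It is the vanishing viscosity limit, and it has no shocks if the flux is Lipschitz in $x$. The theorem covers the relativistic Euler equations with a linear pressure law, and the continuity equation with any bounded adapted velocity. For scalar laws the zero-noise limit is the entropy solution. The exponent $1/2$ is optimal. At $\alpha=1/2$ uniqueness holds for large $\eps$, whereas for $\alpha>1/2$ no noise of class $C^\alpha$ restores uniqueness for the scalar flux $\abs{\rho}e_1$ on the torus.
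\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Noise has long been expected to cure some of the ill-posedness of inviscid fluid equations, and conservation laws are a natural test. Their solutions form shocks, and their weak solutions are not unique. For scalar laws an entropy condition restores uniqueness. For multidimensional systems it does not: the isentropic Euler equations can have infinitely many entropy solutions \cite{DS,CDK}, ill-posedness persists under stochastic forcing \cite{BFH}, and there is no general well-posedness theory for large data. We show that an arbitrarily weak conservative noise, driven by finitely many Wiener processes, makes every system with a Lipschitz flux well posed. We also determine how rough in space the noise has to be.

Let $(M,h)$ be a smooth, closed, connected Riemannian manifold of dimension $d\ge2$. The unknown $\rho=(\rho^1,\dots,\rho^n)$ satisfies
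\begin{equation}\label{eq:target}
d\rho+\Divh f(t,x,\rho)\,dt+\eps\sum_{i=1}^N\Divh(\rho\,a_i)\circ dW^i=0
\quad\text{on }[0,T]\times M,
\end{equation}
with initial datum $\rho_0\in L^2$. Here $a_1,\dots,a_N$ are divergence-free vector fields, $W^1,\dots,W^N$ are independent Wiener processes, and $\eps>0$.

For $n=1$ and $f=\rho u$, this is the stochastic continuity equation studied by Galimberti and Karlsen \cite{GK}. For smooth $a_i$ and $u\in L^1_tW^{1,2}_x$ they proved that weak $L^2$ solutions are renormalized, and hence unique if $\Divh u\in L^1_tL^\infty_x$. In \cite{GK2} they showed that a noise adapted to the geometry gives well-posedness when, in place of the last condition, $u$ is bounded and $\Divh u\in L^p$ with $p>d+2$.

These works belong to the theory of regularization by noise for linear equations, which goes back to Flandoli, Gubinelli, and Priola \cite{FGP}. The obstacle to nonlinear applications was already pointed out in \cite{FGP}. The difference of two solutions solves a linear equation whose coefficients are \emph{random}, and a random velocity can follow a smooth noise and cancel its effect. Accordingly, the well-posedness by noise of Gess and Maurelli \cite{GM} concerns scalar laws that are irregular in $x$, and keeps the entropy condition.

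Spatially rough noise of Kraichnan type \cite{Kra,LJR} behaves differently. Coghi and Maurelli \cite{CM} discovered that it dissipates a negative Sobolev norm, and used this to prove uniqueness for the two-dimensional Euler equations with unbounded vorticity. The resulting gain of regularity was quantified in \cite{GGM,DGP,Row} and applied to active scalars in \cite{BGM,GLP,LT}. The paper \cite{GLP} also treats linear equations with random divergence-free drift. These papers use infinite-dimensional noise on a flat domain, with a covariance that is translation invariant, at least to leading order.

Our main result (Theorem \ref{thm:main}) is that \eqref{eq:target} is well posed in the class of all weak $L^2$ solutions, for a suitable finite family of $C^\alpha$ vector fields with $\alpha<1/2$. The flux has to be Lipschitz in $\rho$, but it may be random and merely measurable in $(t,x)$. For the continuity equation, neither a derivative of $u$ nor a condition on $\Divh u$ is needed. For scalar laws the noise replaces the entropy condition. For the relativistic Euler equations we obtain global existence and uniqueness with large data, vacuum included. Theorem \ref{thm:threshold} shows that uniqueness can be restored by noise of class $C^\alpha$ if and only if $\alpha\le1/2$.

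The idea of estimating differences in a negative norm is taken from \cite{CM}. For Kraichnan's field on $\R^d$, our uniqueness statement should also be accessible through the Fourier estimates of \cite{GGM}, although we have not seen this consequence recorded. With finitely many fields on a manifold a different argument is required. We work with a second order commutator, related to the one of Punshon-Smith \cite{PS} that is used in \cite{GK}. For rough fields, after rescaling, it becomes a negative multiple of the identity, plus a compact operator and a small singular integral. The negative result rests on a separate observation: for $\alpha>1/2$ the noise can be removed by a random $C^1$ change of variables, at the price of a small continuous drift.

Sections \ref{sec:background} and \ref{sec:results} contain the hypotheses and the statements. Section \ref{sec:informal} explains the mechanism, and Section \ref{sec:proof} proves the main theorem. Regularity and the corollaries are treated in Section \ref{sec:cor}, and the threshold in Section \ref{sec:threshold}. The noise is constructed in the appendix.

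\section{Background material and hypotheses}\label{sec:background}

\subsection{Geometric framework}
We fix an isometric embedding $M\subset\R^{\bar d}$. Tangent vectors are viewed as elements of $\R^{\bar d}$, and $\abs{x-y}$ is the Euclidean distance. The gradient on $M$ is written $\nabla$, and derivatives in $\R^{\bar d}$ are written $\partial$. We use $\ip{\cdot}{\cdot}$ and $\norm{\cdot}$ for the inner product and norm of $L^2(M,dV_h)$, and $\norm{\cdot}$ also for the operator norm. A kernel $K(x,y)$ is identified with its integral operator, which acts componentwise on $\R^n$-valued functions.

We always assume that
\begin{equation}\label{eq:a}
a_i\text{ is continuous},\qquad \Divh a_i=0,\qquad Q:=\sum_{i=1}^Na_i\otimes a_i\ \text{ is smooth},
\end{equation}
the divergence being taken in the sense of distributions. Put
$$
\cA\psi:=\tfrac12\Divh(Q\nabla\psi).
$$
For smooth fields this is the It\^o correction $\frac12\sum_ia_i(a_i(\psi))$.

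For $x\ne y$ let $r=\abs{x-y}$, and define
$$
D_\parallel:=\sum_i\Bigl(\bigl(a_i(x)-a_i(y)\bigr)\cdot\frac{x-y}{r}\Bigr)^2,\qquad
D_\perp:=\sum_i\abs{a_i(x)-a_i(y)}^2-D_\parallel.
$$

\begin{definition}[approximate isotropy]
Let $\alpha\in(0,\frac12]$ and $\vartheta\in(0,1)$. A family satisfying \eqref{eq:a} is \emph{$(\alpha,\vartheta)$-isotropic} if there is $r_0>0$ such that
\begin{equation}\label{eq:iso}
\abs{D_\parallel-r^{2\alpha}}+\abs{D_\perp-(d-1+2\alpha)r^{2\alpha}}\le\vartheta r^{2\alpha}
\qquad\text{for }0<r\le r_0.
\end{equation}
\end{definition}

Such fields are of class $C^\alpha$. The ratio $d-1+2\alpha$ is that of the incompressible Kraichnan field.

\begin{proposition}[choice of noise]\label{prop:noise}
For every $M$, $\alpha\in(0,\frac12]$, and $\vartheta\in(0,1)$, there is a finite $(\alpha,\vartheta)$-isotropic family.
\end{proposition}

The proof is given in the appendix.

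\subsection{Stochastic framework}
Let $(\Omega,\mathcal F,\{\mathcal F_t\},\mathbb P)$ satisfy the usual conditions and carry independent $\{\mathcal F_t\}$-Wiener processes $W^1,\dots,W^N$. The filtration may be larger than the one they generate. The flux $f(\omega,t,x,\xi)\in(T_xM)^n$, $\xi\in\R^n$, is progressively measurable, and for some constant $L$,
\begin{equation}\label{eq:f}
\abs{f(\omega,t,x,\xi)-f(\omega,t,x,\xi')}\le L\abs{\xi-\xi'},\qquad \abs{f(\omega,t,x,0)}\le L.
\end{equation}
We write $f(\rho)$ for $f(\omega,t,x,\rho(\omega,t,x))$, and $\mathbb L^2$ for the progressively measurable elements of $L^2(\Omega\times[0,T]\times M)$.

\section{Weak solutions and main results}\label{sec:results}

As is customary for rough noise \cite{LJR,CM}, the Stratonovich equation is understood through its It\^o form. For smooth fields the two are equivalent \cite{GK}.

\begin{definition}[weak $L^2$ solution]
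Let $\rho_0\in L^2(M;\R^n)$, and let $\tau\le T$ be a stopping time. A function $\rho\in\mathbb L^2$ is a \emph{weak solution on $[0,\tau]$} if, for every $\psi\in C^\infty(M)$ and a.e.\ $(\omega,t)$ with $t\le\tau$,
\begin{equation}\label{eq:weak}
\begin{split}
\ip{\rho_t}{\psi}=\ip{\rho_0}{\psi}&+\int_0^t\Bigl(\ip{f(\rho)}{\nabla\psi}+\eps^2\ip{\rho}{\cA\psi}\Bigr)ds\\
&+\eps\sum_i\int_0^t\ip{\rho}{a_i(\psi)}dW^i.
\end{split}
\end{equation}
If no stopping time is mentioned, $\tau=T$.
\end{definition}

The right-hand side of \eqref{eq:weak} defines a continuous $H^{-2}$-valued version of $\rho$, which we always use. The \emph{viscous problem} is \eqref{eq:target} with $\nu\Delta_h\rho\,dt$ added on the right, where $0<\nu\le1$. Its solution is denoted by $\rho^\nu$ (see Section \ref{sec:existence}).

\begin{theorem}[well-posedness]\label{thm:main}
Let $0<\alpha<\frac12$. There is $\vartheta_*=\vartheta_*(M,\alpha)>0$ such that the following holds for every $(\alpha,\vartheta_*)$-isotropic family, every $\eps>0$, and every flux satisfying \eqref{eq:f}.
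\begin{enumerate}
\item For each $\rho_0\in L^2(M;\R^n)$ there is a weak solution $\rho$ on $[0,T]$, and $\rho^\nu\to\rho$ in $\mathbb L^2$ as $\nu\downarrow0$.
\item There is a constant $C$ such that any two weak solutions on $[0,\tau]$ satisfy
$$
\EE\int_0^\tau\norm{\rho_t-\tilde\rho_t}^2dt\le C\norm{\rho_0-\tilde\rho_0}^2.
$$
In particular, weak solutions are pathwise unique.
\end{enumerate}
\end{theorem}

In the next four statements, $\alpha$, $a_1,\dots,a_N$, and $\eps$ are as in Theorem \ref{thm:main}.

\begin{theorem}[absence of shocks]\label{thm:reg}
Assume \eqref{eq:f} and
$$
\abs{f(\omega,t,x,\xi)-f(\omega,t,x',\xi)}\le L(1+\abs\xi)\abs{x-x'}.
$$
Then, for every $\beta<1-\alpha$,
$$
\EE\int_0^T\norm{\rho_t}^2_{H^\beta(M)}dt\le C_\beta\bigl(1+\norm{\rho_0}^2\bigr).
$$
Since $1-\alpha>\frac12$, for a.e.\ $(\omega,t)$ the function $\rho_t$ has no jump across any smooth hypersurface.
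\end{theorem}

\begin{corollary}[continuity equation]\label{cor:linear}
Let $n=1$ and $f=\rho u$, where $u$ is a bounded progressively measurable vector field. For each $\rho_0\in L^2(M)$ there is exactly one weak solution. It is nonnegative if $\rho_0$ is.
\end{corollary}

\begin{corollary}[selection of the entropy solution]\label{cor:scalar}
Let $n=1$ and $\rho_0\in L^\infty(M)$. Let $f=f(x,\xi)$ be deterministic and smooth, with $\Divh f(\cdot,\xi)=0$ for each $\xi$; condition \eqref{eq:f} is not required. Then \eqref{eq:target} has exactly one bounded weak solution, and it satisfies the entropy inequalities \eqref{eq:entropy}. As $\eps\downarrow0$, it converges in $L^1(\Omega\times[0,T]\times M)$ to the entropy solution of $\partial_t\rho+\Divh f(x,\rho)=0$.
\end{corollary}

Consider next the relativistic Euler equations on $\T^d=\R^d/\mathbb Z^d$, with speed of light one and pressure equal to $k$ times the rest-frame energy density, where $0<k<1$. The conserved variables $\rho=(e,m)$ take values in the cone $\mathcal C=\{\abs m\le e\}\subset\R^{1+d}$. The flux is
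\begin{equation}\label{eq:rel}
f(e,m)=\Bigl(m,\ \frac{m\otimes m}{e+p}+pI\Bigr),\qquad f(0)=0,
\end{equation}
where the pressure $p\ge0$ is determined by $(e+p)(e-p/k)=\abs m^2$.

\begin{corollary}[relativistic Euler equations]\label{cor:euler}
For every $\rho_0\in L^2(\T^d;\mathcal C)$, equation \eqref{eq:target} with the flux \eqref{eq:rel} has exactly one $\mathcal C$-valued weak solution on $[0,T]$. It has the regularity stated in Theorem \ref{thm:reg}.
\end{corollary}

\begin{theorem}[the threshold]\label{thm:threshold}\leavevmode
\begin{enumerate}
\item There are $\vartheta_*>0$ and $C_*$, depending only on $M$, such that Theorem \ref{thm:main}(2) holds for every $(\frac12,\vartheta_*)$-isotropic family, provided $\eps^2\ge C_*L$.
\item Let $M=\T^d$, $n=1$, and $f(\rho)=\abs\rho e_1$. Let $a_1,\dots,a_N$ be any fields of class $C^\alpha$, $\alpha>\frac12$, that satisfy \eqref{eq:a}, and let $\eps>0$. On a suitable stochastic basis there are a stopping time $\tau>0$ and a bounded weak solution on $[0,\tau]$ such that $\rho_0=0$ and $\norm{\rho_t}_{L^1}=2t$ for a.e.\ $(\omega,t)$ with $t\le\tau$.
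\end{enumerate}
\end{theorem}

\begin{remark}
Well-posedness here does not come from renormalization, which fails. If $f=0$ and $\rho_0$ is the indicator of a small ball, a renormalized solution would remain the indicator of a set of the same volume. Such a function is not in $H^\beta$ for $\beta>\frac12$, contrary to Theorem \ref{thm:reg}.
\end{remark}

\begin{remark}
The flux of the non-relativistic Euler equations is not globally Lipschitz. Theorem \ref{thm:main} gives uniqueness among weak solutions with values in a set on which it is Lipschitz, but we do not prove that such solutions exist. We also do not identify the limit $\eps\downarrow0$ for systems.
\end{remark}

\section{Informal proof of Theorem \ref{thm:main}}\label{sec:informal}

Suppose that $M=\R^d$, that $Q$ is constant, and that \eqref{eq:iso} holds with $\vartheta=0$ at all distances. Let $w$ be the difference of two solutions and $q$ the difference of their fluxes, so that $\abs q\le L\abs w$. For a radial kernel $G=g(\abs{x-y})$, It\^o's formula gives
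$$
\frac{d}{dt}\EE\ip{Gw}{w}=\eps^2\,\EE\ip{(\cL G)w}{w}+2\,\EE\ip{q}{\nabla Gw},
$$
where $\cL G=\frac12r^{1-d}\bigl(r^{d-1+2\alpha}g'\bigr)'$. For $g=r^{2-2\alpha-d}$, the kernel $\cL G$ is a negative multiple of the Dirac mass. The first term on the right is then $-c\eps^2\EE\norm w^2$. The kernel $\nabla G$ has size $r^{1-2\alpha-d}$, which is locally integrable precisely when $\alpha<\frac12$. In that case the flux term is of lower order, whatever the size of $L$.

For finitely many fields we have only $\vartheta>0$. This adds to $\cL G$ an error of size $\vartheta r^{-d}$, which is not integrable. However, $\Divh a_i=0$ forces each dyadic piece of the error to have almost zero mean. The pieces are therefore almost orthogonal, and their sum is small as an operator on $L^2$.

\section{Rigorous proof of Theorem \ref{thm:main}}\label{sec:proof}

In Sections \ref{sec:kernels}--\ref{sec:basic} we allow $\alpha\in(0,\frac12]$.

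\subsection{Regularizing kernels}\label{sec:kernels}
Let $\phi\in C_c^\infty(\R^{\bar d})$ be radial, nonnegative, nonzero, and supported in $\{\abs z\le\frac12\}$. Write $H(z)=(\phi*\phi)(z)=\mathsf h(\abs z)$, and for $0<\ell\le1$ set
$$
H_\ell(x,y):=\ell^{-d}H\Bigl(\frac{x-y}{\ell}\Bigr),\qquad x,y\in M.
$$
Since $H$ is a convolution square, $\ip{H_\ell w}{w}\ge0$ for every distribution $w$ on $M$.

\begin{lemma}[mass of the kernels]\label{lem:mass}
The functions $x\mapsto\int_MH_\ell(x,y)\,dV_h(y)$ are bounded in $C^2(M)$, uniformly in $\ell$. If $\Psi\in C^\alpha_c(\R^{\bar d})$, then, uniformly in $x$,
$$
\int_M\ell^{-d}\Psi\Bigl(\frac{x-y}{\ell}\Bigr)dV_h(y)=\int_{T_xM}\Psi(v)\,dv+O(\ell^\alpha).
$$
\end{lemma}

\begin{proof}
For small $\ell$, substitute $y=\exp_x(-\ell v)$ in a local orthonormal frame. Then $v$ ranges over a bounded set. Both $(x-y)/\ell$ and the volume density are smooth in $(x,v,\ell)$ up to $\ell=0$, where they equal $v$ and $1$.
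\end{proof}

For a smooth symmetric kernel $K$, define
$$
\cL K:=\cA_xK+\cA_yK+\sum_i\bigl(a_i(x)\cdot\nabla_x\bigr)\bigl(a_i(y)\cdot\nabla_y\bigr)K.
$$
This is a continuous symmetric kernel. Because $\Divh a_i=0$,
\begin{equation}\label{eq:mean}
\int_M\cL K(x,y)\,dV_h(y)=\cA_x\int_MK(x,y)\,dV_h(y).
\end{equation}
Let $b:M\to\R^{\bar d}$ be the smooth map obtained by applying $\cA$ to the coordinate functions. If $K(x,y)=\mathsf K(x-y)$, the chain rule gives
\begin{equation}\label{eq:L}
\cL K=\frac12\sum_i\partial^2\mathsf K\bigl[a_i(x)-a_i(y),\,a_i(x)-a_i(y)\bigr]+\bigl(b(x)-b(y)\bigr)\cdot\partial\mathsf K.
\end{equation}
If moreover $\mathsf K(z)=g(\abs z)$, the first term on the right equals
\begin{equation}\label{eq:radial}
\tfrac12\bigl(g''(r)D_\parallel+r^{-1}g'(r)D_\perp\bigr).
\end{equation}

\subsection{The commutator estimate}
Define
$$
\mathsf p(r):=-\tfrac12r^{2\alpha-1}\mathsf h'(r),\qquad
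P_\ell(x,y):=\ell^{-d}\mathsf p\bigl(\abs{x-y}/\ell\bigr).
$$
The function $\mathsf p$ is continuous and compactly supported. An integration by parts shows that
$$
c_0:=\int_{\R^d}\mathsf p(\abs v)\,dv=\tfrac12(d-2+2\alpha)\int_{\R^d}\abs v^{2\alpha-2}\mathsf h(\abs v)\,dv>0.
$$
Thus the operators $P_\ell$ are compact and uniformly bounded on $L^2$, and $P_\ell\to c_0I$ strongly as $\ell\downarrow0$. Given $\ell_0\in(0,1]$, put $\ell_j=2^{-j}\ell_0$ and
$$
G_J:=\int_{\ell_J}^{\ell_0}\ell^{1-2\alpha}H_\ell\,d\ell,\qquad J=1,2,\dots.
$$

\begin{lemma}[second order commutator]\label{lem:comm}
There is $\vartheta_*=\vartheta_*(M,\alpha)>0$ with the following property. For each $(\alpha,\vartheta_*)$-isotropic family one can choose $\ell_0$ so that, for all $J$,
$$
\cL G_J=P_{\ell_0}-P_{\ell_J}+R_J,\qquad\norm{R_J}\le c_0/4.
$$
\end{lemma}

\begin{proof}
Consider an $(\alpha,\vartheta)$-isotropic family. In this proof $C$ depends only on $M$ and $\alpha$, while $C_a$ may depend on the family. Put
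$$
\mathsf t(r):=\tfrac12r^{2\alpha}\Bigl(\mathsf h''+\frac{d-1+2\alpha}{r}\,\mathsf h'\Bigr)=-r^{1-d}\bigl(r^d\mathsf p\bigr)'.
$$
Then $\mathsf t(\abs\cdot)\in C_c^\alpha$, $\int_{\R^d}\mathsf t(\abs v)\,dv=0$, and $\ell\,\partial_\ell P_\ell=\ell^{-d}\mathsf t(r/\ell)$. Hence the asserted identity holds with
$$
R_J=\int_{\ell_J}^{\ell_0}\mathcal E_\ell\,\frac{d\ell}{\ell},\qquad
\mathcal E_\ell:=\ell^{2-2\alpha}\cL H_\ell-\ell^{-d}\mathsf t(r/\ell).
$$
The kernel $\mathcal E_\ell$ is symmetric and vanishes for $r>\ell$. We claim that, if $\ell_0\le r_0/2$ is small enough in terms of the family and $\vartheta$, then for $\ell\le\ell_0$,
\begin{align}
\abs{\mathcal E_\ell(x,y)}&\le C\vartheta\ell^{-d},\label{eq:E1}\\
\abs{\mathcal E_\ell(x,y)-\mathcal E_\ell(x',y)}&\le C\ell^{-d}\bigl(\abs{x-x'}/\ell\bigr)^\alpha,\label{eq:E2}\\
\Bigl|\int_M\mathcal E_\ell(x,y)\,dV_h(y)\Bigr|&\le C\ell^\alpha.\label{eq:E3}
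\end{align}

The term containing $b$ in \eqref{eq:L} contributes to $\mathcal E_\ell$ a kernel of size $C_a\ell^{2-2\alpha}\ell^{-d}$, with Lipschitz constant $C_a\ell^{2-2\alpha}\ell^{-d-1}$. It satisfies \eqref{eq:E1} and \eqref{eq:E2} once $C_a\ell_0^{2-2\alpha}\le\vartheta$. For the remaining terms, \eqref{eq:E1} follows from \eqref{eq:radial} and \eqref{eq:iso}.

In proving \eqref{eq:E2} we may assume $\abs{x-x'}\le\ell$, by \eqref{eq:E1}. We may also assume $\abs{x-y},\abs{x'-y}\le2\ell$, since otherwise both terms vanish. By \eqref{eq:iso}, $\sum_i\abs{a_i(x)-a_i(y)}^2\le(d+2)\abs{x-y}^{2\alpha}$ at distances up to $r_0$. By the Cauchy--Schwarz inequality, replacing $x$ by $x'$ in the first term of \eqref{eq:L} changes $\ell^{2-2\alpha}\cL H_\ell$ by at most
$$
C\ell^{-d-2\alpha}\Bigl(\ell^{2\alpha}\frac{\abs{x-x'}}{\ell}+\ell^\alpha\abs{x-x'}^\alpha\Bigr).
$$
Together with the H\"older continuity of $\mathsf t$, this gives \eqref{eq:E2}.

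By \eqref{eq:mean} and Lemma \ref{lem:mass}, the left-hand side of \eqref{eq:E3} is at most $C_a\ell^{2-2\alpha}+C\ell^\alpha$. Since $2-2\alpha>\alpha$, \eqref{eq:E3} holds for small $\ell_0$.

Lemma \ref{lem:cotlar} now applies to the kernels $C^{-1}\int_{\ell_{j+1}}^{\ell_j}\mathcal E_\ell\,d\ell/\ell$. It yields $\norm{R_J}\le C\vartheta^{1/2}$, and we choose $\vartheta_*$ accordingly.
\end{proof}

For later use we also require $\vartheta_*\le1/(4d+4)$.

\subsection{The basic estimate}\label{sec:basic}
For a distribution $w$, let
$$
\norm w_G^2:=\lim_{J\to\infty}\ip{G_Jw}{w}\in[0,\infty].
$$
The limit is increasing, and $\norm w_G\le C\norm w$. As $\ell\downarrow0$, $H_\ell$ converges strongly to a positive multiple of the identity, so $\norm\cdot_G$ is a norm on $L^2$. Consequently, for every compact operator $K$ on $L^2$ and every $\eta>0$,
\begin{equation}\label{eq:ehrling}
\norm{Kw}\le\eta\norm w+C_{K,\eta}\norm w_G.
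\end{equation}
Indeed, otherwise there are unit vectors $w_j$ with $\norm{Kw_j}\ge\eta$ and $\norm{w_j}_G\to0$. These converge weakly to zero, which contradicts the compactness of $K$.

\begin{lemma}[the flux operator]\label{lem:B}
Let $B_Jw:=\nabla(G_Jw)$. If $\alpha<\frac12$, then $B_J$ converges in operator norm to a compact operator $B$. If $\alpha=\frac12$, then $\norm{B_J}\le C(M)$, and we let $B$ be the weak operator limit of a subsequence.
\end{lemma}

\begin{proof}
The operator $w\mapsto\nabla(H_\ell w)$ has norm at most $C/\ell$. Hence $\norm{B_J-B_{J'}}\le C\ell_J^{1-2\alpha}$ for $J'>J$ if $\alpha<\frac12$, and each $B_J$ is compact. If $\alpha=\frac12$, then $B_J$ is the tangential part of the operator with kernel
$$
\int_{\ell_J}^{\ell_0}\ell^{-d}(\partial H)\Bigl(\frac{x-y}{\ell}\Bigr)\frac{d\ell}{\ell}.
$$
Since $\partial H$ is odd, the components are antisymmetric, and by Lemma \ref{lem:mass} the integrand has mean $O(\ell^\alpha)$. Apply Lemma \ref{lem:cotlar} with $\vartheta=1$.
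\end{proof}

\begin{proposition}[basic estimate]\label{prop:basic}
Let $w$ satisfy \eqref{eq:weak} on $[0,\tau]$, with $f(\rho)$ replaced by an arbitrary $q\in\mathbb L^2$. Put $y(t)=\EE\bigl[\mathbf 1_{t\le\tau}\norm{w_t}_G^2\bigr]$. Then, for all $t\le T$,
\begin{equation}\label{eq:basic}
\begin{split}
y(t)+\frac{c_0\eps^2}{2}\,\EE\int_0^{t\wedge\tau}\norm w^2ds
\le\norm{w_0}_G^2&+C\eps^2\int_0^ty\,ds\\
&+2\,\EE\int_0^{t\wedge\tau}\ip{q}{Bw}ds.
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Up to time $\tau$, the process $w$ is a continuous square-integrable semimartingale in $H^{-2}$, with
$$
dw=(\eps^2\cA w-\Divh q)\,dt-\eps\sum_i\Divh(wa_i)\,dW^i.
$$
A smooth symmetric kernel $K$ defines a bounded quadratic form on $H^{-2}$. It\^o's formula therefore gives
\begin{equation}\label{eq:ito}
\begin{split}
\EE\ip{Kw_{t\wedge\tau}}{w_{t\wedge\tau}}&=\ip{Kw_0}{w_0}\\
&\quad+\EE\int_0^{t\wedge\tau}\Bigl(\eps^2\ip{(\cL K)w}{w}+2\ip{q}{\nabla(Kw)}\Bigr)ds.
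\end{split}
\end{equation}
Take $K=G_J$. By Lemma \ref{lem:comm}, and by \eqref{eq:ehrling} applied to $P_{\ell_0}$,
$$
\ip{(\cL G_J)w}{w}\le-\ip{P_{\ell_J}w}{w}+\frac{c_0}{2}\norm w^2+C\norm w_G^2.
$$
Let $J\to\infty$, along the subsequence of Lemma \ref{lem:B} if $\alpha=\frac12$. Use monotone convergence on the left of \eqref{eq:ito} and dominated convergence on the right.
\end{proof}

Note that $y\in L^1(0,T)$, because $w\in\mathbb L^2$. Gr\"onwall's inequality can thus be applied to \eqref{eq:basic}.

\subsection{Uniqueness and stability}
Let $\alpha<\frac12$. By \eqref{eq:ehrling} and the compactness of $B$, for each $\eta>0$,
\begin{equation}\label{eq:absorb}
2\abs{\ip{q}{Bw}}\le\eta\norm q^2+\eta\norm w^2+C_\eta\norm w_G^2.
\end{equation}
Apply Proposition \ref{prop:basic} to $w=\rho-\tilde\rho$ and $q=f(\rho)-f(\tilde\rho)$, for which $\norm q\le L\norm w$. With $\eta(L^2+1)=c_0\eps^2/4$ we obtain
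$$
y(t)+\frac{c_0\eps^2}{4}\,\EE\int_0^{t\wedge\tau}\norm w^2ds\le C\norm{w_0}^2+C\int_0^ty\,ds.
$$
Gr\"onwall's inequality proves Theorem \ref{thm:main}(2).

\subsection{Passing to the limit in the viscous problem}\label{sec:existence}
For $v\in H^1$ we have $\Divh(va_i)=a_i(v)$ and
$$
2\ip{\cA v}{v}+\sum_i\norm{a_i(v)}^2=0.
$$
Together with \eqref{eq:f}, this shows that the viscous problem is coercive and weakly monotone in the triple $H^1\subset L^2\subset H^{-1}$. By the variational theory \cite[Chapter 4]{LR}, it has a unique solution
$$
\rho^\nu\in L^2\bigl(\Omega;C([0,T];L^2)\bigr)\cap L^2\bigl(\Omega\times[0,T];H^1\bigr),
$$
and
$$
\EE\norm{\rho^\nu_t}^2+2\nu\,\EE\int_0^t\norm{\nabla\rho^\nu}^2ds=\norm{\rho_0}^2+2\,\EE\int_0^t\ip{f(\rho^\nu)}{\nabla\rho^\nu}ds.
$$
Multiplying by $\nu$ and using Young's inequality,
\begin{equation}\label{eq:visc}
\EE\int_0^t\norm{\nu\nabla\rho^\nu}^2ds\le\nu\norm{\rho_0}^2+\EE\int_0^t\norm{f(\rho^\nu)}^2ds.
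\end{equation}

We now treat the viscosity as part of the flux. Proposition \ref{prop:basic} applies to $w=\rho^\nu$ and $q=f(\rho^\nu)-\nu\nabla\rho^\nu$. By \eqref{eq:visc} and \eqref{eq:f},
$$
\EE\int_0^t\norm q^2ds\le C\Bigl(1+\norm{\rho_0}^2+\EE\int_0^t\norm{\rho^\nu}^2ds\Bigr).
$$
So \eqref{eq:absorb} with small $\eta$ and Gr\"onwall's inequality give, uniformly in $\nu$,
\begin{equation}\label{eq:unif}
\EE\int_0^T\Bigl(\norm{\rho^\nu}^2+\norm{\nu\nabla\rho^\nu}^2\Bigr)ds\le C\bigl(1+\norm{\rho_0}^2\bigr).
\end{equation}

Next take $w=\rho^\nu-\rho^{\nu'}$ and
$$
q=f(\rho^\nu)-f(\rho^{\nu'})-\nu\nabla\rho^\nu+\nu'\nabla\rho^{\nu'}.
$$
The difference of the fluxes is absorbed as in the uniqueness proof. Since $B_J$ is smoothing, an integration by parts gives
$$
\abs{\ip{\nu\nabla\rho^\nu}{Bw}}\le\norm{B-B_J}\norm{\nu\nabla\rho^\nu}\norm w+C_J\,\nu\norm{\rho^\nu}\norm w,
$$
and likewise for $\nu'$. In view of \eqref{eq:unif},
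$$
\EE\int_0^T\bigl\|\rho^\nu-\rho^{\nu'}\bigr\|^2ds\le C\norm{B-B_J}+C_J(\nu+\nu'),
$$
with constants depending on $\rho_0$. Hence $\rho^\nu$ is Cauchy in $\mathbb L^2$ as $\nu\downarrow0$. Every term of the weak formulation passes to the limit, so the limit is a weak solution. This completes the proof of Theorem \ref{thm:main}.\qed

\section{Regularity and applications}\label{sec:cor}

\subsection{Absence of shocks, proof of Theorem \ref{thm:reg}}
It suffices to bound $\rho^\nu$ uniformly in $\nu$, with $\beta=1-\alpha-s$ and $0<s\le\frac14$. Put $\gamma=d-2s$ and
$$
K_\delta:=\int_\delta^1\ell^{2s-1}H_\ell\,d\ell,\qquad
k_\delta:=\bigl(\eps^2\cL+\nu\Delta_{h,x}+\nu\Delta_{h,y}\bigr)K_\delta.
$$
The kernel $K_0$ equals $cr^{-\gamma}$, with $c>0$, plus a smooth kernel. In particular it is a classical pseudodifferential operator of order $-2s$. Formula \eqref{eq:ito} and the positivity of $K_\delta$ give
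$$
0\le\ip{K_\delta\rho_0}{\rho_0}+\EE\int_0^T\Bigl(\ip{k_\delta\rho^\nu}{\rho^\nu}-2\ip{K_\delta\rho^\nu}{\Divh f(\rho^\nu)}\Bigr)dt.
$$
By \eqref{eq:mean} and Lemma \ref{lem:mass}, $\int k_\delta(x,y)\,dV_h(y)$ is bounded uniformly in $x,\delta,\nu$. Since $k_\delta$ is symmetric,
$$
\ip{k_\delta v}{v}\le-\frac12\iint k_\delta(x,y)\abs{v(x)-v(y)}^2dV_h\,dV_h+C\norm v^2.
$$
Moreover $\abs{k_\delta}\le Cr^{-\gamma-2}$, and $r^{-\gamma-2}\abs{v(x)-v(y)}^2$ is integrable for $v\in H^1$. We can therefore let $\delta\downarrow0$ with $\nu$ fixed.

Away from the diagonal, \eqref{eq:L} and \eqref{eq:radial} give
$$
\cL r^{-\gamma}=\tfrac\gamma2r^{-\gamma-2}\bigl((\gamma+1)D_\parallel-D_\perp\bigr)+O(r^{-\gamma}).
$$
For $r\le r_0$, by \eqref{eq:iso},
$$
(\gamma+1)D_\parallel-D_\perp\ge\bigl(2-2\alpha-2s-(d+1)\vartheta_*\bigr)r^{2\alpha}\ge\tfrac14r^{2\alpha}.
$$
Similarly,
$$
(\Delta_{h,x}+\Delta_{h,y})r^{-\gamma}=2\gamma(2-2s)r^{-\gamma-2}+O(r^{-\gamma}),
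$$
which is bounded below. Thus $k_0\ge c\,r^{-d-2\beta}-C$, with $c>0$ and $C$ independent of $\nu$.

Finally, $K_0$ maps $H^{1/2-s}$ into $H^{1/2+s}$. By the Lipschitz hypotheses on $f$,
$$
\abs{\ip{K_0v}{\Divh f(v)}}\le C\norm v_{H^{1/2-s}}\norm{f(v)}_{H^{1/2-s}}\le C\bigl(1+\norm v^2_{H^{1/2-s}}\bigr).
$$
Collecting these bounds,
$$
\EE\int_0^T\norm{\rho^\nu}_{H^\beta}^2dt\le C\Bigl(1+\norm{\rho_0}^2+\EE\int_0^T\norm{\rho^\nu}_{H^{1/2-s}}^2dt\Bigr).
$$
Since $\frac12-s<\beta$, interpolation and \eqref{eq:unif} finish the proof.\qed

\subsection{Continuity equation, proof of Corollary \ref{cor:linear}}
Only positivity remains to be shown. Let $\rho_0\ge0$, and let $v$ be the negative part of $\rho^\nu$. It\^o's formula for the square of the negative part \cite{Kry} gives
$$
\EE\norm{v_t}^2+2\nu\,\EE\int_0^t\norm{\nabla v}^2ds=2\,\EE\int_0^t\ip{vu}{\nabla v}ds.
$$
By Young's and Gr\"onwall's inequalities, $v=0$. Now let $\nu\downarrow0$.\qed

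\subsection{Scalar laws, proof of Corollary \ref{cor:scalar}}
Replace $f(x,\xi)$ by $f(x,\chi(\xi))$, where $\chi\in C_c^\infty(\R)$ is the identity on a large interval. Then \eqref{eq:f} holds. This proves uniqueness among bounded solutions, and provides a solution $\rho$ of the modified equation.

Constants are also solutions. For any constant $c$, the difference $\rho-c$ thus solves the continuity equation with the bounded velocity $(f(\rho)-f(c))/(\rho-c)$, set to zero where $\rho=c$. Corollary \ref{cor:linear} gives $\abs\rho\le\norm{\rho_0}_{L^\infty}$, so $\rho$ solves the original equation.

Let $\eta\in C^2(\R)$ be convex. As $\rho$ is bounded, we may take $\eta''$ bounded. Put $q_\eta(x,\xi)=\int_0^\xi\eta'(\zeta)\partial_\zeta f(x,\zeta)\,d\zeta$, and let $0\le\psi\in C_c^\infty([0,T)\times M)$. Apply It\^o's formula \cite{Kry} to $\ip{\eta(\rho^\nu)}{\psi}$. The two terms containing $\eta''Q(\nabla\rho^\nu,\nabla\rho^\nu)$ cancel, and the term $-\nu\eta''\abs{\nabla\rho^\nu}^2\psi$ is nonpositive. Letting $\nu\downarrow0$, we obtain almost surely
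\begin{equation}\label{eq:entropy}
\begin{split}
\ip{\eta(\rho_0)}{\psi_0}&+\int_0^T\Bigl(\ip{\eta(\rho)}{\partial_t\psi+\eps^2\cA\psi}+\ip{q_\eta(\rho)}{\nabla\psi}\Bigr)dt\\
&+\eps\sum_i\int_0^T\ip{\eta(\rho)}{a_i(\psi)}dW^i\ge0.
\end{split}
\end{equation}

Take expectations in \eqref{eq:entropy}. Along a subsequence of any sequence $\eps\downarrow0$, the laws of $\rho(t,x)$ converge weakly-$*$ to a Young measure $\mu_{t,x}$ with bounded support. This measure satisfies
$$
\ip{\eta(\rho_0)}{\psi_0}+\int_0^T\!\!\int_M\!\int_\R\bigl(\eta\,\partial_t\psi+q_\eta\cdot\nabla\psi\bigr)\,d\mu_{t,x}\,dV_h\,dt\ge0
$$
for all such $\eta$ and $\psi$. By DiPerna's theorem, in the version for closed manifolds and divergence-free fluxes due to Ben-Artzi and LeFloch \cite{BL}, any such Young measure is the Dirac mass at the entropy solution with datum $\rho_0$. This implies the asserted convergence.\qed

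\subsection{Relativistic Euler equations, proof of Corollary \ref{cor:euler}}
The pressure is
$$
p=\tfrac12\Bigl(\sqrt{(1-k)^2e^2+4k(e^2-\abs m^2)}-(1-k)e\Bigr).
$$
So $f$ is homogeneous of degree one, and smooth up to the boundary on $\mathcal C\setminus\{0\}$. Extend it to $\R^{1+d}$ by
$$
f(\rho)=-f(-\rho)\ \text{ on }-\mathcal C,\qquad
f(\rho)=\rho\otimes\frac{e\,m}{\abs m^2}\ \text{ where }\abs e\le\abs m,\ m\ne0.
$$
The definitions agree where $\abs e=\abs m$, because $p=0$ on $\partial\mathcal C$. The extension is continuous, homogeneous of degree one, and piecewise smooth. It is therefore globally Lipschitz, and Theorems \ref{thm:main} and \ref{thm:reg} apply. It remains to show that the solution takes values in $\mathcal C$.

For a unit vector $\zeta$, let $\varphi=e-m\cdot\zeta$, and let $q$ be the corresponding linear combination of the fluxes. We claim that $\abs q\le\abs\varphi$ on $\R^{1+d}$. Where $\abs e\le\abs m$ this is clear, as $q=\varphi\,em/\abs m^2$. By oddness it remains to consider $\mathcal C\setminus\{0\}$. There, put $\varpi=e+p$, $v=m/\varpi$, and $\lambda=1-v\cdot\zeta$. Then
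$$
\varphi=\varpi\lambda-p,\qquad q=\varpi\lambda v-p\zeta,\qquad \varpi(1-\abs v^2)=p(1+1/k).
$$
It follows that $\varphi^2-\abs q^2=\varpi\lambda^2p\,(1/k-1)\ge0$, which proves the claim.

Thus $\varphi(\rho)$ solves a continuity equation whose velocity is bounded by one. It is initially nonnegative, and remains so by Corollary \ref{cor:linear}. Letting $\zeta$ run through a countable dense set gives $\abs m\le e$.\qed

\section{The threshold, proof of Theorem \ref{thm:threshold}}\label{sec:threshold}

\subsection{Uniqueness at $\alpha=1/2$}
For the difference $w$ of two solutions, $2\abs{\ip{q}{Bw}}\le2L\norm B\norm w^2$, and $\norm B\le C(M)$ by Lemma \ref{lem:B}. If $\eps^2\ge8LC(M)/c_0$, this term is absorbed in \eqref{eq:basic}. Gr\"onwall's inequality proves part (1).

\subsection{Removing the noise for $\alpha>1/2$}
For part (2) we absorb $\eps$ into the $a_i$ and assume $\alpha<1$. Write $\cA=\frac12Q:\nabla^2+b\cdot\nabla$, where now $b=\frac12\Div Q$. Let $\Lambda=(1-\Delta)^{1/2}$. Fix $1<\beta<\beta'<\alpha+\frac12$ and $p>\max\{2,d/(\beta-1)\}$, and put $X=H^{\beta,p}(\T^d;\R^d)$. Then
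$$
\norm{\nabla\xi}_{L^\infty}+\norm{\Lambda\xi}_{L^\infty}\le C\norm\xi_X,
$$
and $\nabla\xi$, $\Lambda\xi$ are continuous for $\xi\in X$.

\begin{lemma}[change of variables]\label{lem:conj}
On some stochastic basis there is a continuous adapted $X$-valued process $\xi$, with $\xi_0=0$, having the following properties. Let $\Phi_t(x)=x+\xi_t(x)$ and $J=\det\nabla\Phi$. Before $\norm\xi_X$ reaches $1$,
\begin{align}
d\Phi&=\bigl(b(\Phi)-\Lambda\xi\bigr)dt+\sum_ia_i(\Phi)\,dW^i,\label{eq:Phi}\\
0&=\partial_tJ+\Div\bigl(\adj(\nabla\Phi)\,\Lambda\xi\bigr),\label{eq:J}
\end{align}
where $\adj$ is the adjugate matrix and \eqref{eq:J} holds in the sense of distributions.
\end{lemma}

\begin{proof}
Let $a_i^k=a_i*\phi_k$, where $\phi_k$ is a standard mollifier at scale $1/k$. Put
$$
b^k=\tfrac12\sum_i(a_i^k\cdot\nabla)a_i^k=\tfrac12\Div\sum_ia_i^k\otimes a_i^k.
$$
As in \cite{CET}, the tensor $Q*\phi_k-\sum_ia_i^k\otimes a_i^k$ equals
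$$
\frac12\iint\phi_k(x-y)\phi_k(x-y')\sum_i\bigl(a_i(y)-a_i(y')\bigr)^{\otimes2}dy\,dy',
$$
so its derivatives of order $j$ are $O(k^{j-2\alpha})$. Since $\alpha>\frac12$, it follows that $b^k\to b$ in $C^{\alpha-1/2}$.

Let $\chi$ be a Lipschitz function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Consider
$$
d\xi=-\Lambda\xi\,dt+\chi(\norm\xi_X)\Bigl(b^k(x+\xi)\,dt+\sum_ia_i^k(x+\xi)\,dW^i\Bigr),\qquad\xi_0=0.
$$
We use the standard estimates for convolutions with the analytic semigroup $e^{-t\Lambda}$ \cite{Brz}. For integrands bounded in $H^{\sigma,p}$, the stochastic convolution has H\"older continuous paths in $H^{\sigma',p}$ for every $\sigma'<\sigma+\frac12$, with bounded moments. The deterministic convolution does so for every $\sigma'<\sigma+1$.

For fixed $k$ the coefficients are Lipschitz on $X$. There is thus a unique solution $\xi^k$, and by bootstrapping it is smooth in $x$. Because of the cutoff, the noise coefficients are bounded in $C^\alpha$ and the drift coefficient in $C^{\alpha-1/2}$, uniformly in $k$. Hence $\xi^k$ is bounded in $L^2(\Omega;C^\lambda([0,T];H^{\beta',p}))$ for some $\lambda>0$, and the laws are tight in $C([0,T];X)$.

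By Skorokhod's theorem we may assume that, along a subsequence, $\xi^k$ and its driving Wiener process converge almost surely to a pair $(\xi,W)$. The coefficients converge uniformly. By the usual identification argument (see \cite{BG}), $W$ is a Wiener process in the filtration of $(\xi,W)$, and $\xi$ solves the same equation with $a_i,b$ in place of $a_i^k,b^k$. This gives \eqref{eq:Phi}.

While $\norm{\xi^k}_X<1$, the smooth map $\Phi^k=\mathrm{id}+\xi^k$ satisfies
$$
d\Phi^k=-\Lambda\xi^k\,dt+\sum_ia_i^k(\Phi^k)\circ dW^i.
$$
Since $\Div a_i^k=0$, Jacobi's formula and Piola's identity give \eqref{eq:J} for $\xi^k$. This identity is preserved under convergence in $C([0,T];X)$.
\end{proof}

\subsection{Construction of a nonzero solution}
Set
$$
m^\pm:=\adj(\nabla\Phi)\,(\pm e_1+\Lambda\xi).
$$
Let $\tau$ be the minimum of $T$, $\frac14$, and the first time at which $\norm\xi_X$ reaches a small positive constant. We choose the constant so that, on $[0,\tau]$, $\Phi_t$ is a $C^1$ diffeomorphism and
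\begin{equation}\label{eq:small}
\abs{J-1}\le\tfrac14,\qquad\abs{m^\pm\mp e_1}\le\tfrac14.
\end{equation}
By \eqref{eq:J} and Piola's identity, $\partial_tJ+\Div m^\pm=0$.

Extend $(J,m^\pm)$ by $(1,\pm e_1)$ for $t<0$, and mollify in $(t,x)$ with a kernel that uses only past times. The resulting fields $(J_\delta,m_\delta^\pm)$ are adapted, smooth, and divergence-free in space-time. They satisfy \eqref{eq:small} and converge uniformly to $(J,m^\pm)$ on $[0,\tau]$.

In the region $\{\pm x_1>0\}$, solve by characteristics
$$
J_\delta\,\partial_t\theta+m_\delta^\pm\cdot\nabla\theta=0,\qquad
\theta|_{t=0}=0,\qquad
\theta|_{x_1=0}=1/\abs{m_\delta^\pm\cdot e_1}.
$$
By \eqref{eq:small}, $\{x_1=0\}$ is an inflow boundary. The solution $\theta^\pm_\delta$ is adapted, takes values in $[0,\frac43]$, and vanishes for $\pm x_1>\frac53t$. Since $\frac53\tau<\frac12$, we may extend it by zero to $\T^d$.

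Let $\theta^\pm$ be weak-$*$ limit points of $\theta_\delta^\pm$ in $L^\infty(\Omega\times[0,T]\times\T^d)$. They are progressively measurable and nonnegative, and they vanish outside $\{0<\pm x_1\le\frac53t\}$. As the problem is linear, on $[0,\tau]$ they satisfy
\begin{equation}\label{eq:source}
\partial_t(J\theta^\pm)+\Div(m^\pm\theta^\pm)=\delta_{\{x_1=0\}},\qquad\theta^\pm|_{t=0}=0.
\end{equation}
Put $\theta=\theta^+-\theta^-$. The sources cancel, and $\theta^++\theta^-=\abs\theta$. Therefore
\begin{equation}\label{eq:theta}
\partial_t(J\theta)+\Div\Bigl(\adj(\nabla\Phi)\bigl(\abs\theta e_1+\theta\,\Lambda\xi\bigr)\Bigr)=0.
\end{equation}

Define $\rho_t=\theta_t\circ\Phi_t^{-1}$, so that $\ip{\rho_t}{\psi}=\int J\theta\,\psi(\Phi)\,dx$ for smooth $\psi$. By \eqref{eq:Phi},
$$
d\psi(\Phi)=\bigl((\cA\psi)(\Phi)-\Lambda\xi\cdot(\nabla\psi)(\Phi)\bigr)dt+\sum_i\bigl(a_i(\psi)\bigr)(\Phi)\,dW^i.
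$$
Mollify \eqref{eq:theta} in $x$, apply the product rule for each $x$, and integrate over $\T^d$. Since $\psi\circ\Phi$ is $C^1$, we can integrate by parts and then remove the mollification. Using $\nabla\Phi\,\adj(\nabla\Phi)=JI$, we find
$$
d\ip{\rho}{\psi}=\int J\theta\,d\psi(\Phi)\,dx+\int J\bigl(\abs\theta e_1+\theta\,\Lambda\xi\bigr)\cdot(\nabla\psi)(\Phi)\,dx\,dt.
$$
The terms containing $\Lambda\xi$ cancel. What remains is \eqref{eq:weak} with $f(\rho)=\abs\rho e_1$ and $\rho_0=0$. Integrating \eqref{eq:source} over $\T^d$ gives $\int J\theta^\pm dx=t$, so $\norm{\rho_t}_{L^1}=2t$.\qed

\appendix
\section{Some technical results}

\begin{lemma}[almost orthogonality]\label{lem:cotlar}
Let $\ell_j=2^{-j}\ell_0$ with $\ell_0\le1$, and let $\vartheta\in(0,1]$. Let $E_0,E_1,\dots$ be continuous kernels on $M$, all symmetric or all antisymmetric, with $E_j(x,y)=0$ for $\abs{x-y}>\ell_j$. Suppose that
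\begin{gather*}
\abs{E_j}\le\vartheta\ell_j^{-d},\qquad
\abs{E_j(x,y)-E_j(x',y)}\le\ell_j^{-d}\bigl(\abs{x-x'}/\ell_j\bigr)^\alpha,\\
\Bigl|\int_ME_j(x,y)\,dV_h(y)\Bigr|\le2^{-\alpha j}.
\end{gather*}
Then every finite sum $\sum_jE_j$ has norm at most $C(M,\alpha)\vartheta^{1/2}$.
\end{lemma}

\begin{proof}
For $k\ge j$, the kernel of $E_kE_j$ is
$$
\int E_k(x,x')\bigl(E_j(x',y)-E_j(x,y)\bigr)dV_h(x')+E_j(x,y)\int E_k(x,x')\,dV_h(x').
$$
It vanishes for $\abs{x-y}>2\ell_j$ and is bounded by $C\vartheta2^{-\alpha(k-j)}\ell_j^{-d}$. By Schur's test and (anti)symmetry,
$$
\norm{E_j^*E_k}+\norm{E_jE_k^*}\le C\vartheta2^{-\alpha\abs{k-j}}\qquad\text{for all }j,k.
$$
The Cotlar--Stein lemma \cite[Chapter VII]{Ste} gives the claim.
\end{proof}

The next lemma is a variant of constructions of Assouad \cite{Ass} and Talagrand \cite{Tal}.

\begin{lemma}[approximate helix]\label{lem:helix}
Let $\alpha\in(0,\frac12]$ and $\eta>0$. There is a curve $\Gamma$ from $\R$ to a finite-dimensional Euclidean space such that $\abs\Gamma$ is constant and, for all sufficiently small $u=\abs{t-t'}$,
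$$
(1-\eta)u^{2\alpha}\le\abs{\Gamma(t)-\Gamma(t')}^2\le(1+\eta)u^{2\alpha}.
$$
\end{lemma}

\begin{proof}
Let $\varphi(x)=e^{-2\alpha x}\abs{\exp(ie^x)-1}^2$, so that $\varphi(x)\le4e^{-2\alpha\abs x}$. For $\lambda>1$ put
$$
u_j=\lambda^{-\alpha j}\bigl|e^{i\lambda^ju}-1\bigr|,\qquad\text{so that}\qquad u_j^2=u^{2\alpha}\varphi(\log u+j\log\lambda).
$$
As $\lambda\downarrow1$, the Riemann sums $\log\lambda\sum_{j\in\mathbb Z}\varphi(x+j\log\lambda)$ converge to $\int\varphi$, uniformly in $x$. Fix $\lambda$ close to $1$. The terms with $j<0$ are negligible as $u\to0$. For small $u$, the sum $\sum_{j\ge0}u_j^2$ is thus a constant multiple of $u^{2\alpha}$, up to a relative error that is as small as we wish.

Define $\Gamma^0:\R\to\mathbb C^K$ by
$$
\Gamma^0_l(t)=\sum_{j\ge0,\ j\equiv l\ (\mathrm{mod}\ K)}\lambda^{-\alpha j}e^{i\lambda^jt},\qquad l=1,\dots,K.
$$
Then $\abs{\Gamma^0(t)-\Gamma^0(t')}^2$ differs from $\sum_{j\ge0}u_j^2$ by at most $\sum_{\abs{j-j'}\ge K}u_ju_{j'}$. By the bound on $\varphi$, this is $o(1)u^{2\alpha}$ as $K\to\infty$, uniformly in $u$. Fix $K$ large and append the coordinate $(R^2-\abs{\Gamma^0}^2)^{1/2}$. Its increments are $O(1/R)$ times those of $\Gamma^0$. Take $R$ large and multiply the curve by a constant.
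\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:noise}]
Let $\eta>0$. We first find finitely many smooth functions $\varphi_l$ and smooth vector fields $v_l$, with $\Divh v_l=0$ and $v_l(\varphi_l)=0$, such that for all $x\in M$ and all unit vectors $e\in T_xM$,
\begin{equation}\label{eq:frame}
\begin{split}
&\Bigl|\sum_l\abs{\nabla\varphi_l\cdot e}^{2\alpha}(v_l\cdot e)^2-1\Bigr|\le\eta,\\
&\Bigl|\sum_l\abs{\nabla\varphi_l\cdot e}^{2\alpha}\abs{v_l}^2-(d+2\alpha)\Bigr|\le\eta.
\end{split}
\end{equation}
Fix a nonzero $\zeta\in C_c^\infty((1,2))$ and a small $\lambda>0$. In normal coordinates $y$ at $p\in M$, write $dV_h=\omega\,dy$ and set
$$
v_{p,jk}=\omega^{-1}\zeta(\abs y/\lambda)\abs y^{-1}\bigl(y^j\partial_k-y^k\partial_j\bigr),\qquad j<k.
$$
These fields are smooth and divergence-free. They annihilate a smooth function $\varphi_p$ that equals $\dist(p,\cdot)$ near their support. With $n_p=\nabla\varphi_p$,
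$$
V_p:=\sum_{j<k}v_{p,jk}\otimes v_{p,jk}=\zeta\bigl(\dist(p,\cdot)/\lambda\bigr)^2\bigl(I-n_p\otimes n_p+O(\lambda^2)\bigr).
$$
The tensor $V_p$ does not depend on the choice of normal coordinates, and it is continuous in $p$. Integrating in polar coordinates about $x$,
\begin{multline*}
\int_M\abs{n_p(x)\cdot e}^{2\alpha}V_p(x)\,dV_h(p)\\
=c\lambda^d\Bigl(\int_{\mathbb S^{d-1}}\abs{n\cdot e}^{2\alpha}(I-n\otimes n)\,dn+O(\lambda^2)\Bigr),
\end{multline*}
with $c>0$. Now
$$
\int_{\mathbb S^{d-1}}\abs{n\cdot e}^{2\alpha+2}dn=\frac{1+2\alpha}{d+2\alpha}\int_{\mathbb S^{d-1}}\abs{n\cdot e}^{2\alpha}dn.
$$
Hence the trace of the leading matrix is $d+2\alpha$ times its $(e,e)$ entry, and this entry does not depend on $e$. Take $\lambda$ small, approximate the integral over $p$ by a Riemann sum, uniformly in $(x,e)$, and absorb the weights and the normalization into the fields. This gives \eqref{eq:frame}.

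Let $\Gamma=(\Gamma_\mu)$ be the curve of Lemma \ref{lem:helix}, and define
$$
a_{l,\mu}:=\Gamma_\mu(\varphi_l)\,v_l.
$$
These fields are divergence-free, as one sees by approximating $\Gamma_\mu$ with smooth functions. The tensor $Q=\abs\Gamma^2\sum_lv_l\otimes v_l$ is smooth. Let $r=\abs{x-y}\to0$, and let $e\in T_xM$ be a unit vector with $(x-y)/r=e+O(r)$. Then
\begin{gather*}
a_{l,\mu}(x)-a_{l,\mu}(y)=\bigl(\Gamma_\mu(\varphi_l(x))-\Gamma_\mu(\varphi_l(y))\bigr)v_l(x)+O(r),\\
\abs{\varphi_l(x)-\varphi_l(y)}^{2\alpha}=r^{2\alpha}\abs{\nabla\varphi_l\cdot e}^{2\alpha}+O(r^{4\alpha}).
\end{gather*}
By Lemma \ref{lem:helix} and \eqref{eq:frame}, the left-hand side of \eqref{eq:iso} is at most $(C(d)\eta+o(1))r^{2\alpha}$. Choose first $\eta$ and then $r_0$ small.
\end{proof}

\end{document}
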